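# Hartogs extension of meromorphic maps into spaces with a pluriclosed (k,k)-form

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ivashkovich proved a Hartogs extension theorem for meromorphic maps into manifolds with a pluriclosed metric, and conjectured its analogue for pluriclosed $(k,k)$-forms. We prove the conjecture for all $k$, with the sharp bound on the dimension of the singular set. For a compact target manifold of dimension $k+1$ we show that the singular set is analytic, and that it is empty unless the fundamental group of the target is virtually $\mathbb Z$. This extends the Ivashkovich–Shiffman theorem on threefolds to all dimensions.

## 1. Results

Let $n,k\ge1$. Points of $\mathbb C^n\times\mathbb C^k$ are written $(z,w)$, and $|w|$ is the maximum norm. For $0<r<1$ and a nonempty open set $U\subset\Delta^n$ put
$$R=\{r<|w|<1\},\qquad H=(U\times\Delta^k)\cup(\Delta^n\times R).$$

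A reduced complex space $X$ is *disk-convex in dimension $k$* if for each compact $K\subset X$ there is a compact $\hat K$ such that every meromorphic map $\overline{\Delta^k}\dashrightarrow X$ sending $\partial\Delta^k$ into $K$ has image in $\hat K$. Write $X\in\mathcal P_k$ if, in addition, $X$ carries a strictly positive $(k,k)$-form $\Omega$ with $dd^c\Omega\le0$. Write $X\in\mathcal G_k$ if moreover $dd^c\Omega=0$. By Gauduchon's theorem [Ga], $\mathcal G_k$ contains every compact complex manifold of dimension $k+1$.

### Previous results

* For $k=1$, Ivashkovich [Iv1, Main Theorem and Theorem 2.2] proved that a meromorphic map $H\dashrightarrow X\in\mathcal P_1$ extends to $\Delta^{n+1}\setminus A$, where $A$ is closed, complete $(n-1)$-polar, and $\mathcal H^{2n-1}(A)=0$. If $X\in\mathcal G_1$, transversal spheres around $A$ have homologically nontrivial images. He conjectured the same for every $\mathcal G_k$ [Iv1, §3.1].
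* Ivashkovich and Shiffman [IS] treated compact targets with $k=2$, $n=1$. For larger $k$ they treated $n=1$, $\dim X=k+1$ and holomorphic maps with zero-dimensional fibres. They left general equidimensional maps in dimension greater than three open.
* Chazal [Ch] treated compact targets of dimension at most $k$.

A holomorphic version of the conjecture is posed in [AI]. The difficulty named there is that $\Delta^k\times X$ need not carry a positive pluriclosed $(k,k)$-form, so volumes of graphs are not obviously controlled. The recent paper [Ne] proves extension under finite-volume hypotheses on the map.

### New results

**Theorem A.** *Let $X\in\mathcal P_k$. Every meromorphic map $f:H\dashrightarrow X$ extends meromorphically to $\Delta^{n+k}\setminus A$, where $A$ is a closed set across no point of which the map extends further. Moreover:*

1. *$A$ is locally complete pluripolar and has Hausdorff dimension at most $2n-2$.*
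2. *Suppose $dd^c\Omega=0$. Then $f^*\Omega\in L^1_{\rm loc}(\Delta^{n+k})$, and $\Theta=-dd^c(f^*\Omega)$ is a closed positive current of bidimension $(n-1,n-1)$ with support exactly $A$. If $B\Subset\Delta^{n+k}$ is a convex domain in an affine complex $(k+1)$-plane, with $B\cap A\ne\emptyset$ and $\partial B\cap A=\emptyset$, then*
$$\int_{f_*[\partial B]}d^c\Omega<0 .$$
*In particular $f_*[\partial B]\neq0$ in $H_{2k+1}(X,\mathbb R)$.*
3. *If moreover the periods of $d^c\Omega$ on $H_{2k+1}(X,\mathbb Z)$ form a discrete subgroup of $\mathbb R$, then $A$ is empty or analytic of pure codimension $k+1$.*

A locally complete pluripolar set is complete $(n-1)$-polar. So (1) and (2) prove Ivashkovich's conjecture for all $n$ and $k$, and his theorem is contained in the case $k=1$. The bound $2n-2$ is attained by maps to Hopf manifolds. By (2), $A=\emptyset$ whenever $d^c\Omega$ is exact, for instance when $\Omega$ is closed.

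**Theorem B.** *Let $X$ be a compact connected complex manifold of dimension $k+1$. If the set $A$ of Theorem A is nonempty, then it is analytic of pure codimension $k+1$, the group $\pi_1(X)$ contains $\mathbb Z$ with finite index, and $b_1(X)=1$.*

The next two corollaries settle the equidimensional question of [IS] and the conjecture of [AI].

**Corollary C.** *Let $Y$ be a Stein manifold and $X$ a compact complex manifold, both connected and of the same dimension $\ge2$. Let $K\subset Y$ be compact with connected complement. Every meromorphic map $Y\setminus K\dashrightarrow X$ extends to the complement of a finite set. Small spheres around its nonremovable points have homologically nontrivial images. There are no such points unless $\pi_1(X)$ is virtually $\mathbb Z$ and $b_1(X)=1$.*

**Corollary D.** *Let $n=1$ and $X\in\mathcal G_k$. Assume that $X$ contains no compact uniruled subvariety of dimension $k$, and that every meromorphic map to $X$ from a neighbourhood of $S^{2k+1}\subset\mathbb C^{k+1}$ sends this sphere to zero in homology. Then every holomorphic map $H\to X$ extends holomorphically to $\Delta^{k+1}$.*

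I do not prove that $A$ is analytic for every $X\in\mathcal G_k$. In [IS] discreteness of $A$ is deduced from a uniform gap in the periods of $d^c\Omega$. Such a gap needs an argument, since a finitely generated subgroup of $\mathbb R$ can be dense, and the later accounts [Iv2, AI] state only that $A$ is zero-dimensional. Theorem B supplies the gap when $\dim X=k+1$.

The strategy of combining cycle spaces with a superharmonic volume function comes from [Iv1]. The main new steps are a bound for all mixed volumes by the top one, the treatment of indeterminacy in the ring $R$, and an isoperimetric argument on the universal cover.

## 2. Conventions and standard facts

Complex spaces are reduced and second countable. Forms on them are locally restrictions of smooth forms from an ambient $\mathbb C^N$. Fix a Hermitian metric $\omega$ on $X$, and normalize $dd^c=\frac i\pi\partial\bar\partial$. Positivity is meant in the weak sense, and strict positivity means that locally $\Omega\ge c\,\omega^k$ with $c>0$. We use [De] for standard facts on currents and plurisubharmonic (psh) functions.

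For a meromorphic map $f$ on a manifold, let $\Gamma_f$ be its graph. Let $p,q$ be the projections from a resolution of $\Gamma_f$ to the source and to $X$. Put $f^*=p_*q^*$ on forms. This gives $L^1_{\rm loc}$ forms and commutes with $d$ and $d^c$. Put $f_*=q_*p^!$ on integral homology, where $p^!$ is the Gysin map. This is the ordinary image when $f$ is holomorphic near the cycle. Closed forms define cohomology classes also on singular spaces [BH], and $f^*$ and $f_*$ are adjoint.

Analytic cycles are effective and carry the topology of currents. We use the following standard facts about $k$-cycles in a complex space $M$; see [BM].

**(C1)** A sequence of cycles of locally bounded volume has a convergent subsequence. Convergence of cycles implies local Hausdorff convergence of their supports.

**(C2)** Let $S$ be a manifold and $Y$ a cycle of dimension $\dim S+k$ in $S\times M$, with fibres over $S$ of dimension at most $k$. Then its slices $Y_s$ form a continuous family of $k$-cycles.

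**(C3)** A *scale* for $Z_0$ is an open set $V\subset M$ cut out, in a local embedding, by a polydisc $P\times Q\subset\mathbb C^k_t\times\mathbb C^q_x$, with $|Z_0|\cap(\bar P\times\partial Q)=\emptyset$. The embedding is required to be closed in a neighbourhood of $\bar P\times\bar Q$. Each point of $|Z_0|$ has arbitrarily small scales, in which $t$ may be a generic linear projection. For $Z$ near $Z_0$, the cycle $Z\cap V$ is a branched cover of $P$ of a fixed degree $d$. Such covers correspond to holomorphic maps $P\to{\rm Sym}^dQ$. The power sums $\sum x^\nu$, $0\le\nu_l\le d$, embed ${\rm Sym}^d\mathbb C^q$ as a closed algebraic set.

If $\psi$ is a holomorphic $k$-form, then $t_*(\psi\wedge[Z\cap V])$ is a $\bar\partial$-closed $(k,0)$-current. Hence it equals ${\rm Tr}_Z(\psi)\,dt$ for a holomorphic function ${\rm Tr}_Z(\psi)$, which depends continuously on $Z$. In the situation of (C2), ${\rm Tr}_{Y_s}(\psi)(t)$ is holomorphic in $(s,t)$, being the trace of $ds\wedge\psi$.

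With $y=(t,x)$, define the *moments* of $Z$ by
$$\mu_V(Z)=\big({\rm Tr}_Z(x^\nu dy_I)\big)_{0\le\nu_l\le d,\ |I|=k}.$$
They lie in a finite power of the Banach space $H^\infty(P)$. They depend continuously on $Z$ and determine $Z\cap V$.

## 3. Cycles prescribed near the boundary

The two lemmas of this section adapt Barlet's construction [Ba] and [Iv1, Lemma 1.1]. The latter assumes that $f$ is holomorphic on the ring, which cannot be arranged in general when $k\ge3$. We therefore give direct proofs.

**Lemma 1.** *Let $V$ be a scale for $Z_0$ and $y_0\in|Z_0|\cap V$. Let $t':(M,y_0)\to(\mathbb C^k,0)$ be a holomorphic germ, finite on $|Z_0|$, and let $\psi$ be a germ of holomorphic $k$-form. Let ${\rm Tr}'_Z(\psi)\in H^\infty(P')$ be the trace with respect to $t'$ of the part of $Z$ near $y_0$, where $P'$ is a small polydisc. Then, for $Z$ near $Z_0$,*
$${\rm Tr}'_Z(\psi)=F(\mu_V(Z)),$$
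*where $F$ is holomorphic on a neighbourhood of $\mu_V(Z_0)$ in the ambient Banach space.*

*Proof.* (a) First keep the projection $t$. Let $\{t_0\}\times C$ be a fibre of $|Z_0|\cap V$. Let $\theta=\sum\theta_Idy_I$ be a holomorphic $k$-form near this finite set, depending holomorphically on a parameter $\tau$ near $0$.

Let $p_l(t,\cdot)$ be the monic polynomial of degree $d$ whose roots are the $x_l$-coordinates of the points of $Z$ over $t$. Its coefficients are polynomials in the moments. Put $q_l=(p_l(t,\xi_l)-p_l(t,x_l))/(\xi_l-x_l)$, so that $1/(\xi_l-x_l)=q_l/p_l(t,\xi_l)$ on $Z$. For a small fixed $\delta$ and $(t,Z)$ near $(t_0,Z_0)$, Cauchy's formula gives
$${\rm Tr}_Z(\theta)(t)=\sum_{c\in C}\sum_I\frac1{(2\pi i)^q}\int_{|\xi_l-c_l|=\delta}\theta_I(t,\xi)\,\frac{{\rm Tr}_Z(\prod_l q_l\,dy_I)(t)}{\prod_lp_l(t,\xi_l)}\,d\xi .$$
The numerator and denominator are polynomials in $\xi$ and the moments, and the denominator stays away from zero. So ${\rm Tr}_Z(\theta)$, as a bounded function of $(t,\tau)$ near $(t_0,0)$, depends holomorphically on $\mu_V(Z)$.

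(b) Assume $t(y_0)=0$. By the Nullstellensatz, near $y_0$ we have $t_i^m=\sum_jb_{ij}t'_j+g_i$ with $g_i=0$ on $|Z_0|$. Take a small scale $N$ about $y_0$ with base $\{|t_i|<\varepsilon\}$, and put
$$e_i=\sum_jb_{ij}(t'_j-\tau_j)=t_i^m-v_i,\qquad v_i=g_i+\sum_jb_{ij}\tau_j .$$
For $Z$ near $Z_0$ and $\tau$ small, $|v_i|<\varepsilon^m/4$ on $|Z|\cap\bar N$. We claim that
$${\rm Tr}'_Z(\psi)(\tau)=\frac1{(2\pi i)^k}\int_{|t_i|=\varepsilon}{\rm Tr}_{Z\cap \bar N}\Big(\frac{\det(b)\,\psi}{e_1\cdots e_k}\Big)dt. \tag{1}$$
The lemma follows from (1), part (a), and a partition of unity on the torus. In applying (a), take the form to be zero near the points of the fibre outside $\bar N$.

To prove (1), let $\theta$ be a holomorphic $k$-form near $\bar N$. For $|\sigma|<2$ and $|\zeta_i|<\varepsilon^m/4$, let $J_\theta(\zeta,\sigma)$ be the trace of $\theta$ at $\zeta$ under the map $t^m-\sigma v$ on $Z\cap N$. This map is finite over that range of $\zeta$. Put also
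$$I_\theta(\zeta,\sigma)=\frac1{(2\pi i)^k}\int_{|t_i|=\varepsilon}{\rm Tr}_{Z\cap\bar N}\Big(\frac\theta{\prod_i(t_i^m-\sigma v_i-\zeta_i)}\Big)dt .$$
Both functions are holomorphic, and they agree at $\sigma=0$ by the residue theorem. Both families satisfy
$$\partial_\sigma G_\theta=\sum_i\partial_{\zeta_i}G_{v_i\theta}.$$
For $I$ this follows by differentiating under the integral. For $J$, on an unbranched sheet write $\theta=\gamma\bigwedge_i(d\zeta_i+v_i\,d\sigma)$. The equation $d\theta=0$ on $Z$ then reads $\partial_\sigma\gamma=\sum\partial_{\zeta_i}(v_i\gamma)$. Thus all Taylor coefficients in $\sigma$ agree, and $I_\theta=J_\theta$.

The right side of (1) is therefore the sum of the residues of $\det(b)\psi/(e_1\cdots e_k)$ at the zeros of $e=b(t'-\tau)$ on $Z\cap N$. Take $\tau$ generic and add a small generic constant matrix to $b$. By Sard's theorem all zeros of $e$ become simple zeros in the regular part of $|Z|$. Those with $t'=\tau$ contribute $\psi/dt'$. At the others $\det b=0$, so they contribute nothing. Continuity gives (1). ∎

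**Setting.** For the rest of this section and in §4, $D\subset\mathbb C^n$ is a domain and $f:D\times R\dashrightarrow X$ is meromorphic. We assume:
$$\text{all fibres of }\pi:\Gamma_f\to D\text{ have dimension }k. \tag{E}$$
Put $M=\Delta^k\times X$, and let $Z^f_z$ be the fibre cycles, which lie in $R\times X$.

Fix $r_1\in(r,1)$ and an open set $X_0\Subset X$. For $\rho\in\{r,r_1\}$, let $\mathcal C_\rho$ be the space of pairs $(z,Z)$, with $z\in D$ and $Z$ a $k$-cycle in $M$, such that
$$Z=Z^f_z\ \text{ over }\{|w|>\rho\},\qquad |Z|\cap\{|w|\le r_1\}\subset\Delta^k\times X_0 .$$
Then $\mathcal C_r$ is closed in $\mathcal C_{r_1}$. We write points as $s=(\varphi(s),Z_s)$.

**Lemma 2.** *Each $s_0=(z_0,Z_0)\in\mathcal C_r$ has an open neighbourhood $\mathcal N\subset\mathcal C_{r_1}$ and a set $S$, with $\mathcal N\cap\mathcal C_r\subset S\subset\mathcal N$, such that $S$ is a finite-dimensional reduced complex space, $\varphi|_S$ is holomorphic, and $\{(s,y):y\in|Z_s|\}$ is analytic in $S\times M$.*

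*Proof.* Cover $|Z_0|\cap\{|w|\le r_1\}$ by finitely many scales $V'_\alpha$, obtained from scales $V_\alpha$ by shrinking the bases to $P'_\alpha\Subset P_\alpha$. Choose them so that $\overline{V'_\alpha}\subset V_\alpha$; slightly shrinking the second factor does not change nearby cycles. Let $\mu(Z)=(\mu_{V_\alpha}(Z))_\alpha$, an element of a Banach space $\mathbb E$. Let $L$ be restriction to the smaller bases. It is a compact operator by Montel's theorem.

We first show that near $s_0$ in $\mathcal C_r$,
$$\mu(Z)=F(z,L\mu(Z)) \tag{2}$$
with $F$ holomorphic on an ambient neighbourhood. Fix $\alpha$ and a point $t_0$ close to $\bar P_\alpha$. Near $t_0$, each moment is a sum of local traces at the points $y_0\in|Z_0|$ over $t_0$. If $y_0$ lies in some $V'_\beta$, Lemma 1 expresses this local trace holomorphically through $L\mu(Z)$. Otherwise $y_0$ lies over $R$, and the local trace is a holomorphic function of $(z,t)$ by (E). Insert these local expressions, using a partition of unity, into Cauchy's formula on the distinguished boundary of a polydisc slightly larger than $P_\alpha$. This gives (2).

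The map $(z,\xi)\mapsto\xi-F(z,L\xi)$ has Fredholm differential. By the implicit function theorem, its zero set near $(z_0,\mu(Z_0))$ is an analytic subset $S_1$ of a finite-dimensional submanifold of $D\times\mathbb E$.

Impose on $S_1$ the following analytic conditions: for all $\alpha$ and $t\in P_\alpha$, the entries of $\xi$ corresponding to $x^\nu dt$ are the power sums of a $d_\alpha$-tuple of points of $M$. On the resulting analytic set $S_2$ we obtain continuous families of cycles $Z_\alpha(s)$ in $V_\alpha$, with analytic total support. Add the sets $V_\infty=R\times X$ and $V'_\infty=\{|w|>r_1\}$, with $Z_\infty(s)=Z_z^f$.

For each pair $\alpha\ne\beta$, including $\infty$, cover the compact set $|Z_0|\cap\overline{V'_\alpha}\cap\overline{V'_\beta}$ by finitely many scales relatively compact in $V_\alpha\cap V_\beta$. Define $S\subset S_2$ by requiring that

* $Z_\alpha(s)$ and $Z_\beta(s)$ have the same moments in each of these scales;
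* $\xi_\alpha$ is the tuple of moments of $Z_\alpha(s)$, for each $\alpha\neq\infty$.

The functions involved are continuous on $S_2$ and holomorphic on its regular part. They are therefore holomorphic on the normalization, and their zero sets in $S_2$ are analytic. So $S$ is analytic.

For $s\in S$ near $s_0$, the cycles $Z_\alpha(s)\cap V'_\alpha$ agree on overlaps. Also $|Z_\alpha(s)|\cap\overline{V'_\alpha}\subset\bigcup_\beta V'_\beta$. Hence they glue to a closed cycle $Z_s$ in $M$, depending continuously on $s$, and $(z,Z_s)\in\mathcal C_{r_1}$. Its moments equal $\xi$ on the $P'_\alpha$, hence on the $P_\alpha$. Thus $S$ embeds topologically in $\mathcal C_{r_1}$, with inverse $(z,Z)\mapsto(z,\mu(Z))$. By (2), the image contains all points of $\mathcal C_r$ near $s_0$. ∎

## 4. The continuity principle

Keep the setting of §3 and let $X\in\mathcal P_k$. Let $W$ be the set of $z\in D$ that have a neighbourhood $V$ such that $f$ extends meromorphically to $V\times\Delta^k$. The extensions glue over $W$.

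Fix $r_2\in(r_1,1)$ and a smooth function $0\le\chi(w)\le1$, equal to $1$ near $\{|w|\le r_1\}$ and supported in $\{|w|<r_2\}$. Put
$$a(Z)=\int_Z\chi\Omega,\qquad \Psi=dd^c(\chi\Omega)-\chi\,dd^c\Omega,\qquad \varrho=\pi_*(\Psi\wedge[\Gamma_f]).$$
The form $\Psi$ is supported over a compact part of $R$, so $\varrho$ is a $(1,1)$-current on all of $D$. For almost every $z\in W$, the fibre $Z_z$ of the extended graph is the graph of $f(z,\cdot)$, with multiplicity one. Call such $z$ *generic*, and write $a(z)=a(Z_z)$.

**Proposition 3.** *Assume (E) and $W\ne\emptyset$. Near each point of $D$ there are a continuous function $h$ and a psh function $u\not\equiv-\infty$ such that*
$$u=h-a\ \text{ almost everywhere},\qquad \{u=-\infty\}=D\setminus W .$$
*If $dd^c\Omega=0$, one can take $dd^ch=\varrho$, and then $u$ is pluriharmonic on $W$.*

*Proof.* It suffices to prove this on sufficiently small balls that meet $W$. Indeed, the conclusion makes $W$ dense in such a ball, so $\overline W$ is open and closed in $D$. We therefore replace $D$ by a small ball about a given point $z_0$, and assume that it meets $W$.

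**Step 1: the function $h$.** We find a continuous psh function $h$ with $\pm\varrho\le dd^ch$.

By a partition of unity we may assume that $\Psi$ is supported near one point of $|Z^f_{z_0}|$. Take this point as the origin of a local embedding with coordinates $y$. Choose finitely many generic linear maps $\ell_i$ to $\mathbb C^k$ such that every $k$-plane is mapped isomorphically by one of them. Choose scales $V_i$ with projections $\ell_i$. On their bases choose compactly supported smooth top-degree forms $\kappa_i\ge0$, positive at $0$. The functions
$$h_i(z)=\int_{Z_z^f\cap V_i}\|y\|^2\,\ell_i^*\kappa_i$$
are continuous by (C2). The current $dd^ch_i$ is the direct image from $\Gamma_f$ of $dd^c\|y\|^2\wedge\ell_i^*\kappa_i$. These forms are positive, and near the origin their sum is strictly positive on every $(k+1)$-plane. A multiple of the sum dominates $\pm\Psi$, so a multiple of $\sum h_i$ works.

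If $dd^c\Omega=0$, then $\varrho$ is closed, so $\varrho=dd^cg$ for a real distribution $g$. The distributions $h\pm g$ are psh functions with continuous sum. Both are upper semicontinuous, so both are continuous. In this case replace $h$ by $g$.

In either case, on $W$ we have
$$dd^c(h-a)=dd^ch-\varrho-\pi_*(\chi\,dd^c\Omega\wedge[\Gamma_f])\ge0, \tag{3}$$
with equality in the pluriclosed case.

**Step 2: $a$ controls the whole volume.** We may assume that $f(D\times\{r_1\le|w|\le r_2\})$ is relatively compact. Apply disk-convexity to the generic fibres. It shows that $f(W\times\{|w|<r_2\})$ lies in a compact set $\hat K$. Choose $X_0\supset\hat K$.

Let $\beta=dd^c\|w\|^2$. For $(z,Z)\in\mathcal C_r$ put
$$m_j=\int_{Z\cap\{|w|\le r_1\}}\omega^j\wedge\beta^{k-j}.$$
Strict positivity gives $m_k\le Ca(Z)$. For $j<k$, Stokes' theorem gives
$$\int_Zdd^c(\chi\|w\|^2)\wedge\omega^j\wedge\beta^{k-j-1}=\int_Z\chi\|w\|^2\,dd^c(\omega^j)\wedge\beta^{k-j-1}.$$
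On compact subsets of $X$, the forms $C\omega^{j+1}\pm dd^c(\omega^j)$ are strongly positive for large $C$. By (C2), the volume of $Z$ over $\{r_1\le|w|\le r_2\}$ is locally bounded in $z$. Hence $m_j\le C(1+m_{j+1})$. Descending induction gives
$$\textstyle\sum_jm_j\le C(1+a(Z)), \tag{4}$$
locally uniformly in $z$.

**Step 3: the space of limit cycles.** Call an irreducible component of a cycle in $\mathcal C_{r_1}$ *inner* if it lies over $\{|w|\le r_1\}$. Such a component is compact, so it lies in some $\{w\}\times X$. By (C1), the pairs with no inner component form an open set $\mathcal C^\circ\subset\mathcal C_{r_1}$. By analytic continuation, $\varphi$ is injective on $\mathcal C^\circ$.

Let $W^\circ$ consist of those $z\in W$ whose fibre in the extended graph is $k$-dimensional and has no inner component. It is open and contains the generic points. The set
$$\Sigma^\circ=\{(z,Z_z):z\in W^\circ\}=\mathcal C^\circ\cap\varphi^{-1}(W^\circ)$$
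is open in $\mathcal C_{r_1}$ and homeomorphic to $W^\circ$. Let $\Sigma\subset\mathcal C_r$ be its closure. By (4) and (C1),
$$(\varphi,a):\Sigma\to D\times\mathbb R\quad\text{is proper.} \tag{5}$$

We use the following observation twice.

> (O) Let $V\subset D$ be a domain. Suppose an analytic subset of $V\times M$ is proper over $V\times\Delta^k$ and equals $\Gamma_f$ over $\{|w|>r_1\}$. Then its irreducible component containing that part of $\Gamma_f$ has degree one over $V\times\Delta^k$. So it is the graph of an extension of $f$, and $V\subset W$.

Take $S$ from Lemma 2 at a point of $\Sigma$. Let $S'$ be an irreducible component of $S$ that meets $\Sigma^\circ$. Then $\dim S'=n$ and $\varphi|_{S'}$ has generic rank $n$. We claim that $S'\setminus\Sigma^\circ$ is *thin*, that is, locally contained in a nowhere dense analytic set.

Let $T$ be the set of $(s,w)\in S'\times\Delta^k$ such that $Z_s$ has a component in $\{w\}\times X$. It is the locus where a proper holomorphic map has fibres of dimension $\ge k$, so it is analytic. The map $T\to S'$ has discrete fibres. Suppose $T$ has an irreducible component $T'$ of dimension $n$. There are two cases.

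* If $T'$ meets $\{|w|>r_1\}$, it does so above a point where $\varphi|_{S'}$ is locally biholomorphic. Then $\Gamma_f$ has $k$-dimensional fibres over an $n$-dimensional subset of $D\times R$. This is impossible, since $\Gamma_f$ is irreducible of dimension $n+k$.
* Otherwise $T'$ is finite over $S'$ and maps onto it. Then every $Z_s$ has an inner component, contradicting $S'\cap\Sigma^\circ\neq\emptyset$.

So $\dim T<n$. Hence, for $s$ outside a thin set, $Z_s$ has no inner component and $\varphi|_{S'}$ is locally biholomorphic at $s$. For such $s$, (O) gives $\varphi(s)\in W$, and the fibre of the extended graph is contained in $|Z_s|$. Thus $\varphi(s)\in W^\circ$ and $s\in\Sigma^\circ$. The claim follows.

Consequently $\Sigma$ is locally the union of the components $S'$. The local complex structures agree on $\Sigma^\circ$, where $\varphi$ is a holomorphic homeomorphism onto a manifold and hence biholomorphic. By Riemann's extension theorem their normalizations glue.

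Replace $\Sigma$ by this normalization. It is a normal complex space of pure dimension $n$, containing $\Sigma^\circ$ with thin complement. Property (5) persists, and the incidence set in $\Sigma\times M$ is analytic.

**Step 4: $\varphi(\Sigma)=W$.** Let $z_1\in W$. Choose a line $\ell$ through $z_1$ on which almost all nearby points are generic. The graph of $f$ restricted to $(\ell\cap W)\times\Delta^k$ has $k$-dimensional fibres. By (C2), $a$ stays bounded as generic points of $\ell$ tend to $z_1$. So $z_1\in\varphi(\Sigma)$ by (5).

Conversely, let $z_1\in\varphi(\Sigma)$. The function $\hat u=h\circ\varphi-a$ is continuous on $\Sigma$ and psh on $\Sigma^\circ$, by (3). Hence it is psh on the normal space $\Sigma$. By (5) it attains its maximum over the analytic set $\varphi^{-1}(z_1)$, on a compact set $F_0$. By the maximum principle, $F_0$ is open in $\varphi^{-1}(z_1)$.

Choose an open set $O\Subset\Sigma$ containing $F_0$, with $\bar O\cap\varphi^{-1}(z_1)=F_0$. Choose a ball $V\ni z_1$ disjoint from $\varphi(\partial O)$. Then $O'=O\cap\varphi^{-1}(V)$ is proper over $V$. Its image is analytic and has interior, so it is $V$. By Remmert's theorem,
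$$\{(\varphi(s),y):s\in O',\ y\in|Z_s|\}$$
is analytic in $V\times M$. Now (O) gives $z_1\in W$.

**Step 5: conclusion.** By (3), $h-a$ agrees almost everywhere on $W$ with a psh function $u$. Its value at any point of $W$ is the upper limit of $h-a$ along $W^\circ$. Since $W\subset\varphi(\Sigma)$, it is finite on $W$. By (5) and $\varphi(\Sigma)\subset W$, it tends to $-\infty$ at every point of $\partial W\cap D$. Extend it by $-\infty$ on $D\setminus W$. The result is upper semicontinuous and satisfies the local submean inequality on lines, so it is psh. ∎

## 5. Proof of Theorem A

**Step 1: a first extension.** Choose $r<r'<r''<1$. The locus where $\Gamma_f\to\Delta^n$ has fibre dimension $\ge k+1$ is analytic of dimension at most $n+k-1$. Its part over $\{r'\le|w|\le r''\}$ therefore projects to a closed set $E_0\subset\Delta^n$ contained in countably many submanifolds of dimension at most $n-2$.

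The set $\Delta^n\setminus E_0$ is connected and meets $U$. Apply Proposition 3 there, with the ring $\{r'<|w|<r''\}$. Polar sets in $\mathbb R^{2n}$ have Hausdorff dimension at most $2n-2$. So $f$ extends to $(\Delta^n\setminus E)\times\Delta^k$, where $E$ is closed and $\dim_HE\le2n-2$.

Let $A$ be the set of points across which this densely defined map does not extend. It is closed and lies in $E\times\{|w|\le r\}$. The local extensions glue on its complement.

**Step 2: the dimension of $A$.** For $\lambda\in{\rm Hom}(\mathbb C^k,\mathbb C^n)$ put
$$\pi_\lambda(z,w)=z-\lambda w,\qquad f_\lambda(z,w)=f(z+\lambda w,w).$$
Let $A'\subset A$ be compact. For small $\lambda$, Step 1 applies to $f_\lambda$ over a slightly smaller polydisc. The resulting extension agrees with $f$, since $A$ is too small to disconnect a domain. Hence $\dim_H\pi_\lambda(A')\le2n-2$ for all $|\lambda|<\varepsilon$.

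We now use Kaufman's proof of the Marstrand projection theorem. For $0<s<2n$ and $x=(z,w)$,
$$\int_{|\lambda|<\varepsilon}|\pi_\lambda x|^{-s}\,d\lambda\le C|x|^{-s}.$$
This is clear if $|w|$ is small compared with $|z|$. Otherwise $|w|\asymp|x|$, and $\lambda w$ has density $O(|w|^{-2n})$ on a ball of radius $O(|w|)$.

Suppose $\dim_HA'>2n-2$. By Frostman's lemma, $A'$ carries a probability measure of finite $s$-energy for some $s\in(2n-2,2n)$. By the inequality, its image under almost every $\pi_\lambda$ has finite $s$-energy. Then $\dim_H\pi_\lambda(A')\ge s$, a contradiction.

**Step 3: complete pluripolarity.** Translate a given point of $A$ to $0$. Since $\dim_HA<2n$, almost every $k$-plane $L$ through $0$ meets $A$ only at $0$. For almost every $L$, the part of $\Gamma_f$ over $L\setminus\{0\}$ also has dimension at most $k$. Indeed, $\dim\Gamma_f=n+k$, and containing a given nonzero point is a condition of codimension $n$ on $L$.

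Choose such an $L$. Choose linear coordinates in which $L=\{z=0\}$ and the closed unit polydisc is a small neighbourhood of $0$. Fibre dimension is upper semicontinuous. So for $(z,\lambda)$ in a small polydisc $D\times\Lambda$, the map
$$F(z,\lambda,w)=f(z+\lambda w,w)$$
is meromorphic near the ring $\frac12\le|w|\le1$ and satisfies (E) there. So does each $f_\lambda$, over $D$.

The map $(z,\lambda,w)\mapsto(z+\lambda w,w)$ is a submersion. Hence $F$ extends near a point exactly when $f$ extends near its image. After shrinking $D\times\Lambda$, Proposition 3 gives a psh function $u(z,\lambda)$ that equals $-\infty$ exactly when $\{(z+\lambda w,w):w\in\Delta^k\}$ meets $A$. For a ball $\Lambda'\Subset\Lambda$ and $x$ near $0$, put
$$v(x)=\int_{\Lambda'}u(\pi_\lambda x,\lambda)\,d\lambda .$$
This function is psh and equals $-\infty$ on $A$. If $x\notin A$, almost every $k$-plane through $x$ misses $A$. The integrand is then psh in $\lambda$ and not identically $-\infty$, so $v(x)>-\infty$. This proves (1).

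From now on $dd^c\Omega=0$. In these local coordinates we restrict $\pi_\lambda$ to the box $\{\pi_\lambda\in D,\ |w|<1\}$. We write $u_\lambda=h_\lambda-a_\lambda$ for the local functions given by Proposition 3 for $f_\lambda$. Their $-\infty$ set is $E_\lambda=\pi_\lambda(A)$.

**Step 4: the current $\Theta$.** Put $T=f^*\Omega$. Since $a_\lambda\in L^1_{\rm loc}$, Fubini's theorem shows that the nonnegative form $T\wedge\pi_\lambda^*dV$ is integrable near $0$. The forms $\pi_\lambda^*dV$, $\lambda\in\Lambda$, span the constant $(n,n)$-forms. Thus $T\in L^1_{\rm loc}$, and $\Theta=-dd^cT$ is a closed current supported in $A$.

We use the following case of [DS, Theorem 1.3]; see also [DEE].

> If a positive current is $dd^c$-closed outside a closed, locally complete pluripolar set, and has locally finite mass near that set, then $dd^c$ of its trivial extension is negative.

Apply this to $T\wedge\sigma^*dV$ for every linear map $\sigma:\mathbb C^{n+k}\to\mathbb C^{n-1}$. It follows that $\Theta$ is positive.

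In the box, $\chi=1$ near $A$. So $dd^ca_\lambda=\varrho_\lambda-(\pi_\lambda)_*\Theta$, where $\varrho_\lambda=dd^ch_\lambda$. That is,
$$dd^cu_\lambda=(\pi_\lambda)_*\Theta. \tag{6}$$
If $\Theta$ vanished near a point of $A$, a small enough box there would make $u_0$ pluriharmonic, although $u_0(0)=-\infty$. Hence ${\rm supp}\,\Theta=A$.

**Step 5: the shells.** Let $B$ be a convex domain in a $(k+1)$-plane, with $\partial B\cap A=\emptyset$. Take affine coordinates $(z',y)\in\mathbb C^{n-1}\times\mathbb C^{k+1}$ in which the plane is $\{z'=0\}$. For a small ball $D'\ni0$, choose a cutoff $\eta(y)\in C_c^\infty(B)$, $0\le\eta\le1$, equal to $1$ near $A\cap(D'\times B)$. Let $\kappa\ge0$ be a compactly supported top-degree form on $D'$ with integral $1$; if $n=1$, take $\kappa=1$.

In the complement of $A$, the form $-d\eta\wedge\kappa$ is Poincaré dual to $\partial B$. Therefore
$$m(B):=-\int_{f_*[\partial B]}d^c\Omega=\int d\eta\wedge d^cT\wedge\kappa=\int\eta\,\Theta\wedge\kappa\ \ge0. \tag{7}$$

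Suppose $m(B)=0$ and $x\in A\cap B$. Then $\Theta\wedge dV(z')=0$ near $x$. Tilting the plane slightly about $x$ does not change the homology class of $\partial B$ in the complement of $A$. So $\Theta\wedge\sigma^*dV=0$ near $x$ for every linear map $\sigma$ close to $z'$. Finitely many of the forms $\sigma^*dV$ span the constant $(n-1,n-1)$-forms. Hence $\Theta=0$ near $x$, contradicting Step 4. This proves (2).

**Step 6: analyticity.** Suppose all positive periods of $d^c\Omega$ are at least $c>0$. Fix $\lambda$ and $z_0\in E_\lambda$. On a generic line $\ell\ni z_0$, the function $u_\lambda|_\ell$ is not identically $-\infty$, and its Riesz mass at $z_0$ is the Lelong number $\nu(u_\lambda,z_0)$. Since $E_\lambda\cap\ell$ is polar, there are arbitrarily small discs $\delta\subset\ell$ centred at $z_0$ with $\partial\delta\cap E_\lambda=\emptyset$.

The Riesz mass in $\delta$ is $\int_{\partial\delta}d^cu_\lambda$. It is unchanged by small translations of $\delta$, since $u_\lambda$ is pluriharmonic near $\partial\delta$. By (6) and (7) it equals $m(B)$ for $B=\pi_\lambda^{-1}(\delta)$. This is a positive period, so it is at least $c$. Shrinking $\delta$ gives $\nu(u_\lambda,z_0)\ge c$.

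Thus $E_\lambda=\{\nu(u_\lambda,\cdot)\ge c\}$, which is analytic in $D$ by Siu's theorem [Si]. By Step 3, near $0$ we have $A=\bigcap_{\lambda\in\Lambda'}\pi_\lambda^{-1}(E_\lambda)$. So $A$ is analytic, of dimension at most $n-1$. By the support theorem, $\Theta$ is a combination of the integration currents of the $(n-1)$-dimensional components of $A$. Since ${\rm supp}\,\Theta=A$, there are no other components. ∎

## 6. Proof of Theorem B

Let $\Omega$ be a Gauduchon $(k,k)$-form and suppose $A\neq\emptyset$. Take $B=\delta\times\Delta^k$ as in Step 6, with $\lambda=0$; its construction did not use the hypothesis on periods. Then $m=m(B)>0$.

Replace $B$ by a generic small parallel translate, and restrict $f$, $A$, $T$ and $u=u_0$ to it. By Fubini's theorem, (7), and $\mathcal H^{2n-1}(A)=0$, we are in the following situation:

* $A\subset B$ is compact with $\mathcal H^1(A)=0$, and $f:B\setminus A\dashrightarrow X$ is meromorphic.
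* $\int d\eta\wedge d^cT=m$ for every $\eta\in C_c^\infty(B)$ equal to $1$ near $A$.
* After subtracting a constant, $u\le0$ is subharmonic on $\delta$. It is harmonic off the closed polar set $\{u=-\infty\}$, which contains the projection of $A$.

Since $m\ne0$, the map $f$ has generic rank $k+1$.

**The universal cover $\tilde X$ has at least two ends.** The union of $A$ and the indeterminacy set is closed in $B$ and has $\mathcal H^{2k}$-measure zero. Its complement is therefore simply connected. So is a resolution $Y$ of $\Gamma_f$, which contains that complement as a Zariski open set. Hence $Y\to X$ lifts to $q:Y\to\tilde X$.

The image of a sphere surrounding $A$ is nonzero in $H_{2k+1}(X,\mathbb R)$ and comes from $\tilde X$. Thus
$$H^1_c(\tilde X,\mathbb R)\cong H_{2k+1}(\tilde X,\mathbb R)\neq0 .$$
Since $H^1(\tilde X,\mathbb R)=0$, the space $\tilde X$ has at least two ends.

By the theorems of Hopf and Stallings [St], $\pi_1(X)$ is then either virtually $\mathbb Z$ or contains a nonabelian free group. We exclude the second case by a length–area argument in the spirit of Ahlfors and Gromov.

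**Cutoffs of bounded energy.** Let $\vartheta$ be smooth, convex and nondecreasing, with $\vartheta=0$ on $(-\infty,-1]$ and $\vartheta(0)=1$. The functions $v_j=\vartheta(u/j)$ are smooth and psh on $B$, with values in $[0,1]$. They vanish near $A$ and tend to $1$ almost everywhere. Fix $\eta$ as above. Computing on $Y$,
$$2\int\eta^2\,dv_j\wedge d^cv_j\wedge T\le\int\eta^2\,dd^c(v_j^2)\wedge T=\int v_j^2\,dd^c(\eta^2T)\le C. \tag{8}$$
The last bound holds because $dd^c(\eta^2T)$ is a fixed compactly supported smooth form on $Y$.

**Excluding a free subgroup.** Suppose $\pi_1(X)$ is nonamenable. Then $\tilde X$ has positive Cheeger constant [Br]. That is, $\int|g|\,dV\le C\int|dg|$ for every compactly supported function $g$ of bounded variation on $\tilde X$.

Put $\nu=q^*dV$. Where $q$ is locally biholomorphic, $dv\wedge d^cv\wedge T$ is uniformly comparable to $|dv|^2\nu$, with the norm pulled back from $\tilde X$. Apply the Cheeger inequality to $g=q_*(v^2)$, for which $dg=q_*d(v^2)$. With the Cauchy–Schwarz inequality this gives
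$$\int v^2\,\nu\le C\int dv\wedge d^cv\wedge T,\qquad v\in C_c^\infty(B\setminus A).$$
Take $v=\eta v_j$. By (8) and Fatou's lemma, $\int\eta^2\nu<\infty$.

Let $O\subset\{\eta=1\}$ be a neighbourhood of $A$, and let $\zeta\in C_c^\infty(O)$, $0\le\zeta\le1$, equal $1$ near $A$. By Stokes' theorem,
$$m=\lim_j\int v_j\,d\zeta\wedge d^cT=-\lim_j\int\zeta\,dv_j\wedge d^cT .$$
The form $d^c\Omega$ is bounded on $X$, so $|dv_j\wedge d^cT|\le C|dv_j|\,\nu$. By Cauchy–Schwarz and (8),
$$m\le C\,\nu(O\setminus A)^{1/2},$$
with $C$ independent of $O$. The right side tends to $0$ as $O$ shrinks to $A$. This is a contradiction.

So $\pi_1(X)$ is virtually $\mathbb Z$, and $b_1(X)\le1$. Since $m\ne0$, the group $H_{2k+1}(X,\mathbb Z)\cong H^1(X,\mathbb Z)$ is infinite cyclic. Thus $b_1(X)=1$ and the periods of $d^c\Omega$ are discrete. Theorem A(3) finishes the proof. ∎

## 7. Proofs of the corollaries

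**Proof of Corollary C.** Let $k+1=\dim Y$. Call a map *almost meromorphic* if it is meromorphic off a closed discrete subset of its domain.

Let $\sigma$ be strictly psh near a point $x$, with $\sigma(x)=0$ and $d\sigma(x)\ne0$. Then an almost meromorphic map on $\{\sigma>0\}$ extends almost meromorphically across $x$. To see this, choose coordinates centred at $x$ in which $\{\sigma\le0\}$ is strictly convex and meets $\{z=0\}$ only at $x$. A suitably scaled figure $H$, with $n=1$, lies in $\{\sigma>0\}$ and avoids the singular points. Theorem B applies to it. The extension agrees with the given map, because the part of the polydisc in $\{\sigma>0\}$ is connected.

Consequently, almost meromorphic maps extend downwards through compact regular levels of strictly psh functions. They also extend across any totally real submanifold $E$. Indeed, $E$ does not disconnect locally, and it lies locally in the zero set of $\sigma=g+C\,{\rm dist}(\cdot,E)^2$, where $g|_E=0$, $dg\ne0$ and $C$ is large.

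By the standard handle construction [Fo, Lemma 6.7], there is a strictly psh Morse exhaustion $\rho$ of $Y$, with distinct critical values, that has the following property. For each critical value $c$ of positive index there are $\epsilon>0$, a totally real disc $E$ with boundary in $\{\rho\le c-\epsilon\}$, and a strictly psh function $\tau$ near $\{\rho\le c\}$ such that:

* $\{\tau\le1\}$ is compact and contains $\{\rho\le c\}$ in its interior;
* $\tau$ has no critical values in $(0,1]$;
* $\{\tau\le0\}\subset\{\rho\le c-\epsilon\}\cup E$.

Start from a superlevel set of $\rho$ disjoint from $K$, and extend downwards. At a critical value of positive index, extend through the levels of $\tau$ and then across $E$. A local minimum is a totally real submanifold of dimension zero and is crossed directly. There are finitely many critical values to pass, so we obtain an almost meromorphic map on $Y$.

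It equals $f$ on the connected set $Y\setminus K$. Its singular set is thus a closed discrete subset of $K$, hence finite. The remaining assertions follow from Theorems A and B applied near each singular point. ∎

**Proof of Corollary D.** Here $\dim_HA=0$, so each point of $A$ is the centre of a sphere avoiding $A$. Theorem A(2) and the hypothesis give $A=\emptyset$.

The indeterminacy set of the extension is analytic and misses $H$. It is therefore finite over a proper analytic subset of $\Delta$, so it is discrete. Over any of its points, the fibre of the normalized graph has pure dimension $k$, by purity of the exceptional locus over a smooth base.

By Hironaka's Chow lemma, the graph is locally dominated by a sequence of blow-ups with smooth centres. So each component of this fibre is bimeromorphic to the exceptional divisor of such a blow-up, and is uniruled. It maps finitely to $X$, contradicting the hypothesis. Hence the extension is holomorphic. ∎
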